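\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\cg}{cov.gen}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\title[Subvarieties of symmetric powers]{Subvarieties of symmetric powers that are not of general type, in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an $n$-fold is swept out by a family of zero-cycles of bounded degree that is not of general type if, and only if, it has a correspondence of bounded bidegree with an $n$-fold that is not of general type. This extends to every dimension the qualitative form of theorems of Abramovich--Harris and Frey on curves. We also obtain a finiteness theorem of Castelnuovo--Severi type and, under the Bombieri--Lang conjecture, a structure theorem for varieties with a dense set of points of given degree.
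\end{abstract}

\maketitle

\section{Introduction}
The points of degree $k$ on a variety $X$ over a number field give rational points of the symmetric power $X^{(k)}$. By the Bombieri--Lang conjecture they should accumulate only along subvarieties of $X^{(k)}$ that are not of general type. One is thus led to a geometric problem: to describe the varieties that are swept out by the cycles of such a subvariety.

For a curve $C$ the answer is classical. If $C^{(k)}$ contains a positive-dimensional subvariety not of general type, then $C$ has gonality at most $2k$. Together with Faltings' theorem, this bounds the gonality of curves with infinitely many points of degree $k$ (Abramovich--Harris \cite{AH}, Frey \cite{Frey}; see \cite{HS} for $k=2$). These points need not come from a map of degree at most $k$ to a rational or elliptic curve (Debarre--Fahlaoui \cite{DF}). However, Kadets and Vogt \cite{KV} reduced their study, through coverings, to curves of genus bounded in terms of $k$.

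The arguments for curves rely on the Jacobian, and in higher dimension much less is known. Arapura and Archava \cite{AA} computed the Kodaira dimension of $X^{(k)}$ itself. Cadorel, Campana and Rousseau \cite{CCR} studied its subvarieties, in particular for hypersurfaces and quotients of bounded domains. Uniruled subvarieties are controlled by the covering gonality, which is large when the canonical forms of $X$ separate many points \cite{BDELU}. To our knowledge, no structure theorem valid for all varieties has appeared.

In this work we prove one. A subvariety $T\subseteq X^{(k)}$ is a \emph{sweeping family of degree $k$} if its general member consists of $k$ distinct points, permuted transitively by monodromy, and its members cover $X$. No assumption is made on the dimension of $T$. The main results are the following.

\begin{theorem}[see Corollary \ref{characterization}]
For all $n,k$ there is an integer $d(n,k)$ with the following property. If an $n$-fold $X$ has a sweeping family of degree $k$ that is not of general type, then there are generically finite dominant rational maps
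$$X\dashleftarrow X'\dashrightarrow Y$$
of degree at most $d(n,k)$, with $Y$ not of general type. Conversely, such a diagram gives a sweeping family not of general type, of degree at most $\deg(X'/Y)$.
\end{theorem}

More precisely, the family itself is composed with an $n$-dimensional one that is either not of general type or covered by curves of bounded genus (see Theorem \ref{structure}). This is a geometric analogue of the reduction of Kadets and Vogt.

The key point is that a single self-correspondence of $X$, of bounded degree, accounts for all the families at once.

\begin{theorem}[see Theorem \ref{pairs}] \label{intro2}
For all $n,k$ there is an integer $g(n,k)$ with the following property. Let $X$ be an $n$-fold of general type that is not covered by curves of genus less than $g(n,k)$. Then there is a closed subset $R\subset X\times X$, possibly empty, not containing the diagonal and of degree at most $(3k^2)^{2n}$ over each factor, such that the general member of every sweeping family of degree at most $k$ that is not of general type contains two distinct points $x,x'$ with $(x,x')\in R$.
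\end{theorem}

Theorem \ref{pairs} applies also to families of general type whose volume is small compared with that of their universal family. As a consequence we bound the number of heavily ramified primitive maps of given degree from $X$, as the Castelnuovo--Severi inequality does for pencils on a curve (see Corollary \ref{CS}). All of this is unconditional. The arithmetic consequence is conditional:

\begin{theorem}[see Corollary \ref{arithmetic}]
Assume the Bombieri--Lang conjecture, and let $X$ be an $n$-fold over a number field. If its points of degree at most $k$ are Zariski dense, then $X_{\CC}$ has a correspondence of degrees at most $d(n,k)$ with an $n$-fold not of general type. If $X$ is as in Theorem \ref{intro2}, then every point $x$ of degree at most $k$ outside a proper closed subset has a conjugate $x'\neq x$ with $(x,x')\in R$.
\end{theorem}

The proofs use the largeness of the volume of $X$ and of its subvarieties, which provides many pluricanonical divisors on $X\times X$ that are very singular along the diagonal. If $T$ is not of general type, the points of its members collide often. This forces all those divisors to be singular along a second subvariety, and a dimension count leaves room for only a few such subvarieties.

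The use of an auxiliary section on a product, and of its first non-vanishing derivative, goes back to Vojta \cite{Vojta} and Faltings \cite{Faltings}. Proposition \ref{smallgenus} adapts the chain arguments of Campana, Nadel and Koll\'ar--Miyaoka--Mori \cite{Campana,Nadel,KMM}. Degrees of correspondences were proposed as birational invariants by Lazarsfeld and Martin \cite{LM}.

\section{Preliminaries}

\subsection{Notation}
Except in Section \ref{points} we work over $\CC$. Varieties are irreducible and, unless they are parameter spaces or total spaces of families of curves, projective. An $n$-fold has dimension $n\geq1$. A subset is \emph{very general} if it contains the complement of a countable union of proper closed subsets.

The volume $\vol(X)$ is the volume of the canonical divisor of a resolution, and $X$ is of general type if $\vol(X)>0$. If $X'\dashrightarrow X$ is dominant of degree $a$, then $\vol(X')\geq a\vol(X)$. A \emph{correspondence of bidegree $(a,b)$} between $X$ and $Y$ is a variety $X'$ with dominant rational maps to $X$ and $Y$ of finite degrees $a$ and $b$.

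For a section $s$ of a line bundle on a smooth variety, $\mult_Zs$ is its multiplicity at a general point of the subvariety $Z$. The diagonal of $X\times X$ is denoted by $\Delta$. A real numerical class of curves is \emph{movable} if it is non-negative on all effective divisors. Thus a divisor is big if and only if it is positive on all non-zero movable classes.

\subsection{Families of zero-cycles} \label{families}
Let $T\subseteq X^{(k)}$ be a subvariety whose general member is reduced. Let $S$ be a component of the preimage of $T$ in $X^k$, let $G\subseteq\mathfrak{S}_k$ be its stabilizer, and let $f_1,\ldots,f_k:S\to X$ be the projections. They are pairwise distinct, and $S\to T$ is generically a Galois cover with group $G$.

\begin{definition}
$T$ is a \emph{sweeping family of degree $k$} if $G$ is transitive and the $f_i$ are surjective. In this case $I_T=\{(x,t)\in X\times T\mid x\in t\}$ is irreducible, of degree $k$ over $T$.
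\end{definition}

This notion depends only on the birational class of $X$, and $\dim T\geq\dim X$.

Suppose that $G$ preserves a partition of $\{1,\ldots,k\}$ into blocks of size $l$. The image $Y$ of the map $\sum_{i\in B}f_i:S\to X^{(l)}$ does not depend on the block $B$. It is a sweeping family of degree $l$, because the stabilizer of $B$ is transitive on $B$. We say that $T$ is \emph{composed with} $Y$. Regarding a member of $T$ as a sum of $k/l$ points of $Y$, we see that $T$ is birational to a sweeping family of degree $k/l$ on $Y$.

\subsection{Volume, covering genus and Seshadri constants} \label{models}
Let $X$ be an $n$-fold of general type. By \cite{BCHM} it has a canonical model $X_{\rm can}$. We always choose $X$ smooth and dominating $X_{\rm can}$, and we denote by $P$ the pull-back of $K_{X_{\rm can}}$. It is a nef and big $\mathbb{Q}$-divisor, and $K_X-P$ is effective and exceptional. Hence
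$$K_X\cdot P^{n-1}=P^n=\vol(X).$$
We set $V_m:=H^0(X,mP)$, where $m>0$ is always such that $mK_{X_{\rm can}}$ is Cartier.

By Hacon--McKernan, Takayama and Tsuji \cite{HM,Takayama,Tsuji}, there is an integer $r=r_n$ such that $|rK|$ is birational on every smooth variety of general type of dimension at most $n$.

The \emph{covering genus} $\cg(X)$ is the least $g$ such that $X$ is covered by a family of curves of geometric genus $g$. Since the Chow variety has countably many components, the curves of smaller genus avoid a very general subset of $X$.

\begin{lemma} \label{seshadri}
If $\cg(X)\geq g$, then the Seshadri constant of $P$ at a very general point is at least $g^{1/2n}/(nr)$.
\end{lemma}

\begin{proof}
Passing to a higher model, we may assume that the moving part $M$ of $|rK_X|$ is free. The divisor $rP-M$ is effective, because $r(K_X-P)$ lies in the fixed part. Let $\Pi$ be the very general set of points that lie on no curve of genus less than $g$, lie outside the support of $rP-M$, and lie in the open set that $|M|$ maps isomorphically.

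Let $V$ be a subvariety of dimension $e\geq1$ that meets $\Pi$. It is birational to a projective variety of degree $\delta=M^e\cdot V\leq r^eP^e\cdot V$. The general linear curve sections of that variety have genus less than $\delta^2$, and some of them meet $\Pi$. Hence $\delta^2>g$ and $(P^e\cdot V)^{1/e}\geq g^{1/2n}/r$.

We conclude by \cite[Theorem 3.1]{EKL}: if $L$ is nef and $(L^e\cdot V)^{1/e}\geq e\alpha$ for all $e\geq1$ and all $e$-dimensional $V$ meeting a given very general set, then the Seshadri constant of $L$ at a very general point is at least $\alpha$.
\end{proof}

\subsection{Positivity of the cotangent bundle}

\begin{lemma} \label{slopes}
Let $S$ be smooth and not uniruled, and let $\gamma$ be a movable class. Every subsheaf $\mathcal F\subseteq\Omega_S$ satisfies $c_1(\mathcal F)\cdot\gamma\leq K_S\cdot\gamma$. Every line bundle $N$ with a non-zero map to $\Omega_S^{\otimes\mu}$ satisfies $N\cdot\gamma\leq\mu K_S\cdot\gamma$.
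\end{lemma}

\begin{proof}
By \cite{BDPP}, $K_S$ is pseudo-effective. By \cite[Theorem 1.2]{CP}, so is the determinant of every torsion-free quotient of $\Omega_S$. This gives the first claim, and shows that the maximal $\gamma$-slope of $\Omega_S$ is at most $K_S\cdot\gamma$. The second claim follows because maximal slopes with respect to movable classes are additive under tensor products \cite[Theorem 4.2]{GKP}.
\end{proof}

The next estimate is linear in $\vol(X)$, which is what matters for us.

\begin{lemma} \label{differentials}
Let $X$ be of general type and let $t$ be a positive integer. As $m\to\infty$,
$$\sum_{j<tm}h^0\bigl(X,\Sym^j\Omega_X\otimes\OO_X(2mP)\bigr)\leq\bigl(t^n(t+2)^nP^n+o(1)\bigr)\frac{m^{2n}}{(n!)^2}.$$
\end{lemma}

\begin{proof}
Let $A$ be an ample $\mathbb{Q}$-divisor and let $H$ be a large very ample multiple of it. Cutting by general members of $|H|$ gives smooth subvarieties $X=X_0\supset\cdots\supset X_{n-1}=C$. By Miyaoka's generic semipositivity theorem \cite{Miyaoka}, $\Omega_X|_C$ is nef, so its maximal slope is at most $K_X\cdot C$.

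Set $\mathcal E_j:=\Sym^j\Omega_X\otimes\OO_X(2mP)$. For $j<tm$, every line subbundle of $\mathcal E_j|_C$ has degree at most $b:=m(tK_X+2P)\cdot C$. A bundle on $C$ whose line subbundles have degree at most $c$ has at most $\max\{c+1,0\}$ times its rank independent sections, since no section vanishes to order $c+1$ at a point. Filtering by the orders of vanishing along $X_1,\ldots,X_{n-1}$ we get
\begin{align*}
h^0(X,\mathcal E_j)&\leq\sum_{\nu\in\mathbb{N}^{n-1}}h^0\bigl(C,\mathcal E_j(-|\nu|H)|_C\bigr)\\
&\leq\rk\mathcal E_j\sum_{\nu\in\mathbb{N}^{n-1}}\max\{b-|\nu|H^n+1,0\}.
\end{align*}
The last sum does not depend on $j$ and is asymptotic to
$$\frac{b^n}{n!\,(H^n)^{n-1}}=\frac{\bigl((tK_X+2P)\cdot A^{n-1}\bigr)^n}{(A^n)^{n-1}}\cdot\frac{m^n}{n!}.$$
The first factor on the right tends to $(t+2)^nP^n$ as $A$ tends to $P$. Finally $\sum_{j<tm}\rk\mathcal E_j=\binom{tm+n-1}{n}\sim(tm)^n/n!$.
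\end{proof}

\subsection{Some techniques}

\begin{lemma} \label{leading}
Let $h:S\to M$ be a morphism of smooth varieties, let $s\neq0$ be a section of a line bundle $L$ on $M$, and let $\mu=\mult_{h(S)}s$. Then $h^*(\Sym^\mu\Omega_M\otimes L)$ has a non-zero section $\sigma$ with the following property. If $N\subset M$ is a smooth subvariety and $\nu=\mult_Ns\geq\mu$, then the local components of $\sigma$ lie in $(I_N\cdot\OO_S)^{\nu-\mu}$.
\end{lemma}

\begin{proof}
The multiplicity of $s$ is at least $\mu$ at every point of $h(S)$, with equality at the general one. So the pull-back of the $\mu$-jet of $s$ is a non-zero section of the subbundle $h^*(\Sym^\mu\Omega_M\otimes L)$ of the bundle of jets. Its components are pull-backs of derivatives of $s$ of order $\mu$, and these lie in $I_N^{\nu-\mu}$.
\end{proof}

We can now dispose of the varieties of small covering genus.

\begin{proposition} \label{smallgenus}
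Let $X$ be an $n$-fold of general type and let $g=\cg(X)$. Then there is a dominant rational map $X\dashrightarrow\PP^e\times B$, with $e\geq1$, of degree at most $r^n(2g)^{n^2}$.
\end{proposition}

\begin{proof}
Choose a smooth family $p:\mathcal C\to A$ of connected curves of genus $g\geq2$, over a smooth variety of dimension $n-1$, and a dominant morphism $q:\mathcal C\to X$. Let $U\subseteq X$ be a dense open set over which $q$ is finite and \'etale. The \emph{members through} $y\in U$ are the curves $q(\mathcal C_a)$ with $a\in p(q^{-1}(y))$. Call a subvariety $V$ meeting $U$ \emph{saturated} if it contains all members through points of $V\cap U$.

Suppose that $V$ meets $U$ and is not saturated. Every component $V'$ of $q^{-1}(V\cap U)$ dominates $V$. For one of them, the closure $V^+$ of $q(p^{-1}(p(V')))$ contains $V$ and has dimension $\dim V+1$. Every saturated subvariety containing $V$ contains $V^+$. Starting from $x\in U$ we thus obtain a chain
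$$\{x\}=V_0\subset V_1\subset\cdots\subset V_e=F(x),\qquad V_{j+1}=V_j^+,\quad e\geq1,$$
where $F(x)$ is the smallest saturated subvariety through $x$.

Let $k_0\subset\CC$ be a countable algebraically closed field of definition of all the data. Call a point of $X$ \emph{generic} if it lies on no proper closed subset defined over $k_0$. Generic points are conjugate over $k_0$, so $e$ is the same for all of them. By minimality $F(y)=F(x)$ whenever $x$ and $y\in F(x)$ are generic, and $F(x)$ is defined over $k_0(x)$. Hence the Chow point of $F(x)$ defines a rational map $f:X\dashrightarrow B$ whose fibre through a generic $x$ is $F(x)$. Passing to a higher model of $X$ and shrinking $A$ and $U$, we may assume that $f$ is a morphism.

Fix a generic $x$. Then $F=F(x)$ is smooth and of general type. The map $f\circ q$ factors through $A$, so $q^{-1}(F)$ is a smooth family of curves, \'etale over $F\cap U$. Therefore, if $C=\mathcal C_a$ gives a member through a point of $F\cap U$, then $q^*\Omega_F|_C$ embeds, with full rank, in an extension of $\omega_C$ by a trivial bundle. In particular $K_F\cdot C\leq2g-2$, and line subsheaves of $\Sym^\mu(q^*\Omega_F|_C)$ have degree at most $\mu(2g-2)$.

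Let $0\neq s\in H^0(F,mK_F)$ and $\mu_j:=\mult_{V_j}s$, so that $\mu_e=0$. Apply Lemma \ref{leading} to a general one of the curves that sweep out $V_{j+1}$, taking for $N$ its given point on $V_j$. We get
$$\mu_j-\mu_{j+1}\leq(\mu_{j+1}+m)(2g-2),\quad\text{that is,}\quad\mu_j+m\leq(2g-1)(\mu_{j+1}+m).$$
So no non-zero section of $mK_F$ vanishes to order $(2g)^em$ at $x$, and $\vol(F)\leq(2g)^{e^2}$. The $r$-canonical map of the generic fibre of $f$ is birational onto a variety of degree at most $r^e\vol(F)$. A general linear projection to $\PP^e$, defined over $\CC(B)$, gives the required map.
\end{proof}

\section{Subvarieties close to the diagonal}
In this section $X$ is an $n$-fold of general type, chosen as in \S\ref{models}. For a positive integer $\kappa$ set
$$D_\kappa:=\bigl((3\kappa+1)(3\kappa+3)\bigr)^n,\qquad g_\kappa:=\bigl(nr(D_\kappa+2)\bigr)^{2n}.$$
We regard the elements of $V_m\otimes V_m$ as sections on $X\times X$.

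\begin{definition}
A subvariety $Z\subseteq X\times X$ is \emph{$\kappa$-close} if $Z\neq\Delta$, $Z$ dominates both factors, and
$$(\kappa+1)\mult_Zs\geq\mult_\Delta s-2\kappa m$$
for all $m$ and all non-zero $s\in V_m\otimes V_m$. We denote by $R_\kappa$ the union of the $\kappa$-close subvarieties. It is symmetric in the two factors.
\end{definition}

\begin{theorem} \label{count}
If $\cg(X)\geq g_\kappa$, then there are finitely many $\kappa$-close subvarieties. They have dimension $n$, and the sum of their degrees over either factor is at most $D_\kappa$.
\end{theorem}

\begin{proof}
Write $D=D_\kappa$. Let $Z$ be the union of finitely many $\kappa$-close subvarieties. It is enough to show that the general fibre of the first projection $Z\to X$ has at most $D$ points. Suppose that it has more.

By Lemma \ref{seshadri} there is a very general set $\Pi\subseteq X$ where the Seshadri constant of $P$ is greater than $D+1$ and $X\to X_{\rm can}$ is a local isomorphism. Each component of $Z$ dominates both factors. So, for a very general $x$, we can find distinct points $y_0,\ldots,y_D\in\Pi$ and holomorphic maps $y_a(\cdot)$, defined near $x$, with $y_a(x)=y_a$ and $(x',y_a(x'))\in Z$ for all $x'$.

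Blow up $X_{\rm can}$ at the points $y_a$, with exceptional divisors $E_a$. For small $\delta>0$ each class $P-(1+\delta)(D+1)E_a$ is nef. Hence their average $P-(1+\delta)\sum E_a$ is nef, and $P-\sum E_a$ is ample. By Serre vanishing, for large $m$ the restriction map
$$V_m\longrightarrow\bigoplus_{a=0}^D\OO_X(mP)\otimes\OO_X/\mathfrak m_{y_a}^m$$
is surjective. Choose a subspace $U_m\subseteq V_m$ that maps isomorphically. By continuity, for $x'$ near $x$, no non-zero element of $U_m$ vanishes to order $m$ at all the points $y_a(x')$.

Set $t=3\kappa+1$, and suppose that $0\neq s\in V_m\otimes U_m$ satisfies $\mult_\Delta s\geq tm$. By the definition of closeness, $s$ has multiplicity at least $m$ at every point of $Z$. Then $s(x',\cdot)\in U_m$ vanishes to order $m$ at all the $y_a(x')$, so it is zero for all $x'$ near $x$. This gives $s=0$, which is absurd.

Thus $V_m\otimes U_m$ injects into the space of sections on the subscheme defined by $I_\Delta^{tm}$. Since $I_\Delta^j/I_\Delta^{j+1}=\Sym^j\Omega_X$, Lemma \ref{differentials} yields
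$$\dim V_m\cdot\dim U_m\leq\bigl(t^n(t+2)^nP^n+o(1)\bigr)\frac{m^{2n}}{(n!)^2}.$$
But $\dim V_m\sim P^nm^n/n!$ and $\dim U_m\sim(D+1)m^n/n!$. The volume cancels, and we get $D+1\leq t^n(t+2)^n=D$, a contradiction.
\end{proof}

The next proposition produces close subvarieties from pairs of maps that often coincide.

\begin{proposition} \label{close}
Let $S$ be smooth and not uniruled, and let $f_1,f_2:S\to X$ be distinct surjective morphisms. Suppose that the scheme-theoretic preimage of $\Delta$ under $h=(f_1,f_2)$ is a divisor $E$. If there is a movable class $\gamma$ with
$$0<K_S\cdot\gamma\leq\kappa\,E\cdot\gamma,$$
then $Z=h(S)$ is $\kappa$-close.
\end{proposition}

\begin{proof}
Let $0\neq s\in V_m\otimes V_m$, $\nu=\mult_\Delta s$ and $\mu=\mult_Zs$. We may assume $\nu\geq\mu$. Since the $f_i$ are dominant, $f_i^*\Omega_X$ is a subsheaf of $\Omega_S$. Hence $h^*\Sym^\mu\Omega_{X\times X}$ embeds in a direct sum of copies of $\Omega_S^{\otimes\mu}$, and Lemma \ref{leading} gives a non-zero map
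$$\OO_S\bigl((\nu-\mu)E-mf_1^*P-mf_2^*P\bigr)\longrightarrow\Omega_S^{\otimes\mu}.$$
By the first part of Lemma \ref{slopes}, $f_i^*P\cdot\gamma\leq f_i^*K_X\cdot\gamma\leq K_S\cdot\gamma$. By the second part,
$$(\nu-\mu)\,E\cdot\gamma\leq(\mu+2m)\,K_S\cdot\gamma\leq\kappa(\mu+2m)\,E\cdot\gamma.$$
Dividing by $E\cdot\gamma>0$ gives $(\kappa+1)\mu\geq\nu-2\kappa m$.
\end{proof}

\section{The structure of sweeping families}
For every sweeping family $T$ of degree $k$ we have $k\vol(T)\leq\vol(I_T)$. The following theorem says that this is nearly an equality, unless $T$ is related to $R_\kappa$.

\begin{theorem} \label{pairs}
Let $0<\epsilon\leq1$ and let $\kappa\geq k(k-1)/\epsilon$ be a positive integer. Let $X$ be an $n$-fold of general type with $\cg(X)\geq g_\kappa$, and let $T$ be a sweeping family of degree $k$ such that
\begin{equation} \label{smallvolume}
k\vol(T)\leq(1-\epsilon)^{\dim T}\vol(I_T).
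\end{equation}
\begin{enumerate}
\item The general member of $T$ contains distinct points $x,x'$ with $(x,x')\in R_\kappa$.
\item $T$ is composed with a sweeping family $Y$ of dimension $n$ and degree $l\geq2$.
\item For each $l$, all the families $Y$ of degree $l$ obtained in this way have together at most $D_\kappa^{2l-2}$ members through a general point of $X$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $\epsilon=1$, condition \eqref{smallvolume} says that $T$ is not of general type. For $\kappa=k(k-1)$ we have $D_\kappa\leq(3k^2)^{2n}$. So Theorem \ref{intro2} follows from Theorems \ref{count} and \ref{pairs}.
\end{remark}

\begin{proof}
Note that \eqref{smallvolume} forces $k\geq2$. Replace $T$ by a resolution. Let $S_0$ be its normalization in the Galois cover of \S\ref{families}. It is finite over $T$, and it carries an action of $G$ and surjective morphisms $f_1,\ldots,f_k$ to $X$, permuted by $G$. Let $S\to S_0$ be a resolution on which the preimage of $\Delta$ under each $(f_i,f_j)$, $i\neq j$, is a divisor $E_{ij}$. Let $\pi:S\to T$ be the induced map.

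The map $(f_1,\ldots,f_k):S\to X^k$ is generically finite onto its image, and each $f_i$ is dominant. It follows that $\sum f_i^*P$ is big. Moreover $S$ is not uniruled: otherwise some $f_i$ would send the covering rational curves to a covering family of rational curves on $X$.

\smallskip
\emph{Step 1: a movable class.} Set $\Theta:=\pi_*K_S/|G|=K_T+\sum_B(1-1/e_B)B$, where $e_B$ is the ramification index of $S_0\to T$ over the prime divisor $B$. The pull-back of $\Theta$ to $S_0$ is $K_{S_0}$, and $S$ dominates $I_T$ with degree $|G|/k$. Hence
$$\vol(\Theta)\geq\vol(S)/|G|\geq\vol(I_T)/k.$$
If $K_T-(1-\epsilon)\Theta$ were big we would have $\vol(T)>(1-\epsilon)^{\dim T}\vol(\Theta)$, against \eqref{smallvolume}. So it is non-positive on some non-zero movable class $\gamma_T$.

Let $\gamma=\pi^*\gamma_T$, so that $N\cdot\gamma=\pi_*N\cdot\gamma_T$ for every divisor $N$ on $S$. This class is non-zero and movable, it vanishes on the divisors contracted by $\pi$, and
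\begin{equation} \label{ramified}
(K_S-\pi^*K_T)\cdot\gamma\geq\epsilon\,K_S\cdot\gamma.
\end{equation}
Also, by Lemma \ref{slopes}, $kK_S\cdot\gamma\geq\sum f_i^*P\cdot\gamma>0$.

\smallskip
\emph{Step 2: ramification comes from collisions.} Let $\Gamma\subset S$ be a prime divisor that is not contracted by $\pi$. It comes from a prime divisor of $S_0$, whose inertia group is cyclic, generated by an element $\sigma$ of order $e$. The coefficient of $\Gamma$ in $K_S-\pi^*K_T$ is $e-1$.

Suppose $e>1$, and let $(i_1\ldots i_c)$ be a cycle of $\sigma$ with $c\geq2$; put $i_{c+1}=i_1$. The maps $f_{i_1},\ldots,f_{i_c}$ agree on $\Gamma$. At the generic point of $\Gamma$, the ideal of $E_{i_ai_{a+1}}$ is generated by the functions $u\circ f_{i_a}-u\circ f_{i_{a+1}}$, with $u$ regular on a suitable affine open subset of $X$. These functions vanish on $\Gamma$ and are invariant under $\sigma^c$. Now $\sigma^c$ acts trivially on $\Gamma$, and on its conormal line it acts by a primitive $(e/c)$-th root of unity. So the functions vanish to order at least $e/c$.

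Summing over $a$, the coefficient of $\Gamma$ in $\sum_{i\neq j}E_{ij}$, taken over ordered pairs, is at least $e$. With \eqref{ramified} we obtain
$$\epsilon\,K_S\cdot\gamma\leq\sum_{i\neq j}E_{ij}\cdot\gamma.$$
Hence $0<K_S\cdot\gamma\leq\kappa E_{ij}\cdot\gamma$ for some $i\neq j$. By Proposition \ref{close}, $(f_i,f_j)(S)\subseteq R_\kappa$. This proves (1).

\smallskip
\emph{Step 3: blocks.} Join $i\neq j$ by an edge if $(f_i,f_j)(S)\subseteq R_\kappa$. This graph is $G$-invariant and has an edge. So its connected components are blocks for $G$, of a common size $l\geq2$. Let $Y$ be the corresponding family. Its general member is a set of $l$ points that is connected for the relation $R_\kappa$.

By Theorem \ref{count}, outside a proper closed subset of $X$ each point has at most $D_\kappa$ neighbours for $R_\kappa$. The components of $R_\kappa$ are generically finite over both factors, so a walk of length $2l-2$ from a general point $x$ avoids that subset. A connected set of $l$ points containing $x$ is the set of vertices of such a walk, as one sees by going around a spanning tree. Hence there are at most $D_\kappa^{2l-2}$ such sets. It follows that $I_Y\to X$ is generically finite, so that $\dim Y=n$, and that the degrees of these maps add up to at most $D_\kappa^{2l-2}$. This proves (2) and (3).
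\end{proof}

A dominant rational map is \emph{primitive} if the corresponding field extension has no intermediate field.

\begin{corollary} \label{CS}
Let $\epsilon,k,\kappa,X$ be as in Theorem \ref{pairs}. Up to birational equivalence of the target, there are at most $D_\kappa^{2k-2}$ primitive maps $X\dashrightarrow T$ of degree $k$ with $k\vol(T)\leq(1-\epsilon)^n\vol(X)$.
\end{corollary}

\begin{proof}
The fibres form a sweeping family birational to $T$, with $I_T$ birational to $X$. By primitivity it coincides with the family $Y$ of Theorem \ref{pairs}.
\end{proof}

We now drop all hypotheses on $X$.

\begin{theorem} \label{structure}
Let $X$ be any $n$-fold, let $T$ be a sweeping family of degree $k$ that is not of general type, and let $\kappa\geq k(k-1)$ be a positive integer. Then $T$ is composed with a sweeping family $Y$, of some degree $l\geq1$, such that:
\begin{enumerate}
\item $\dim Y=n$, and at most $D_\kappa^{2l-2}$ members of $Y$ pass through a general point of $X$;
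\item either $Y$ is not of general type, or $\cg(Y)<g_\kappa$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on $k$, with $\kappa$ fixed. If $X$ is not of general type, or if $\cg(X)<g_\kappa$, take $l=1$ and $Y=X$. This includes the case $k=1$.

Otherwise Theorem \ref{pairs}, with $\epsilon=1$, shows that $T$ is composed with a family $Y_1$ of degree $l_1\geq2$ that satisfies (1). So $T$ is birational to a sweeping family of degree $k/l_1$ on the $n$-fold $Y_1$. By induction, this is composed with a family $Y_2\subseteq Y_1^{(l_2)}$ that satisfies (1) and (2).

Blocks of blocks are blocks, so $T$ is composed with the image $Y$ of $Y_2$ in $X^{(l_1l_2)}$. Since $Y$ sweeps out $X$, the map $Y_2\to Y$ is generically finite. Therefore $\dim Y=n$ and $Y$ inherits (2). The number of members through a general point is at most
$$D_\kappa^{2l_1-2}D_\kappa^{2l_2-2}\leq D_\kappa^{2l_1l_2-2}.\qedhere$$
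\end{proof}

\begin{corollary} \label{characterization}
Let $k\geq2$ and $\kappa=k(k-1)$. If an $n$-fold $X$ has a sweeping family of degree at most $k$ that is not of general type, then it has a correspondence of bidegree $(a,b)$ with an $n$-fold not of general type, where
$$a\leq(3k^2)^{4n(k-1)},\qquad b\leq k\,r^n(2g_\kappa)^{n^2}.$$
Conversely, a correspondence of bidegree $(a,b)$ with an $n$-fold not of general type gives a sweeping family on $X$ of degree at most $b$ that is not of general type.
\end{corollary}

\begin{proof}
Take $Y$ as in Theorem \ref{structure} and $X'=I_Y$. If $Y$ is of general type, compose $X'\to Y$ with the map of Proposition \ref{smallgenus}, whose target is uniruled.

Conversely, given $X\dashleftarrow X'\dashrightarrow Y$, replace $X'$ by its image in $X\times Y$. Its fibres over $Y$ form a sweeping family $T$ of degree at most $b$. The map $Y\dashrightarrow T$ is dominant, and it is generically finite because $\dim T\geq n$. So $\vol(T)\leq\vol(Y)=0$.
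\end{proof}

\begin{remark}
For fixed $n$ the bound on $b$ is polynomial in $k$. The constants are not meant to be sharp: for curves they are much weaker than those of \cite{AH,Frey}.
\end{remark}

\begin{remark}
The family $T$ may have dimension greater than $n$ without being uniruled. If $X$ is a double cover of a K3 surface $Y$, then $Y^{(j)}$ gives a sweeping family of degree $2j$, dimension $2j$ and Kodaira dimension $0$.
\end{remark}

\begin{remark}
The members of $Y$ in Theorem \ref{structure} need not be the fibres of a map. Let $C$ be a hyperelliptic curve of large genus with simple Jacobian and involution $\iota$. Then $X=C^{(n)}$ is of general type, and its covering genus is the genus of $C$. The pairs $\{c+N,\ \iota(c)+N\}$, with $c\in C$ and $N\in C^{(n-1)}$, form a sweeping family of degree $2$ birational to $\PP^1\times C^{(n-1)}$. It has $n$ members through a general point. We do not know whether, in general, the correspondence in Corollary \ref{characterization} can be replaced by a rational map from $X$ of bounded degree.
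\end{remark}

\section{Points of bounded degree} \label{points}
The \emph{Bombieri--Lang conjecture} asserts that the rational points of a positive-dimensional variety of general type over a number field are not Zariski dense.

\begin{corollary} \label{arithmetic}
Assume the Bombieri--Lang conjecture. Let $X$ be a geometrically irreducible $n$-fold over a number field $K\subset\CC$, let $k\geq2$, and let $\kappa=k(k-1)$.
\begin{enumerate}
\item If the points of degree at most $k$ over $K$ are Zariski dense, then $X_\CC$ has a correspondence with an $n$-fold not of general type, of bidegree bounded as in Corollary \ref{characterization}.
\item Suppose that $X_\CC$ is of general type and $\cg(X_\CC)\geq g_\kappa$. Then every point $x$ of degree at most $k$ outside a proper closed subset has a $K$-conjugate $x'\neq x$ with $(x,x')\in R_\kappa$.
\end{enumerate}
\end{corollary}

\begin{proof}
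Let $\Sigma$ be a dense set of points of degree at most $k$. We may assume that they all have the same degree $j$. Their Galois orbits are $K$-points of $X^{(j)}$. Some component $T_0$ of the closure of this set of orbits has members that cover $X$. It has dense $K$-points, so it is geometrically irreducible.

Over $\overline K$, let $S$ be a component of the preimage of $T_0$ in $X^j$. One of the projections $f:S\to X$ is surjective. The sum of the distinct conjugates of $f$ under the stabilizer of $S$ defines a dominant rational map from $T_0$ to a sweeping family $T$ of degree at most $j$. This map is defined over a finite extension of $K$, over which $T$ has dense rational points. By the conjecture $T$ is not of general type, and (1) follows from Corollary \ref{characterization}.

For (2), suppose that the points without such a conjugate are dense, and take them as $\Sigma$. By Theorem \ref{pairs}, the general member of $T$ contains two distinct points forming a pair in $R_\kappa$. Hence so does the general member of $T_0$. This is impossible, because the orbits of points of $\Sigma$ are dense in $T_0$.
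\end{proof}

\begin{remark}
The set $R_\kappa$ does not depend on $K$. Suppose that $X$ is as in (2), and that $\Delta$ is the only subvariety of $X\times X$ that dominates both factors with degree at most $(3k^2)^{2n}$. Then $R_\kappa$ is empty. Unconditionally, all sweeping families of degree at most $k$ on $X$ are then of general type. Under the conjecture, the points of degree at most $k$ are not dense over any number field.
\end{remark}

\end{document}
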